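\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\NS}{{\tt (NS)}}
\newcommand{\HR}{{\tt (H)}}
\newcommand{\FE}{{\tt (FE)}}

\begin{document}

\title[Continuity of Lyapunov exponents for dependent noise]{Continuity of Lyapunov exponents for weak Bernoulli and finite energy noise}
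\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37H15; Secondary 37A50, 60B20, 60J05}
\keywords{Lyapunov exponents, weak Bernoulli processes, finite energy, Harris chains, flat bundles}

\begin{abstract}
We prove that the Lyapunov exponents of products of finitely many invertible matrices depend continuously on the matrices whenever the driving process is weak Bernoulli, or is ergodic and has finite energy. The dimension is arbitrary, and neither irreducibility nor a rate of mixing is assumed. We also construct a very weak Bernoulli process for which continuity fails. The positive results follow from a theorem on holomorphic families of random matrices with a logarithmic moment, which covers positive Harris chains as well. The same method shows that the Lyapunov spectrum of a flat bundle of any rank over a hyperbolic surface of finite area, with non-expanding cusp monodromy, is a continuous function of the monodromy.
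\end{abstract}

\maketitle

\section{Introduction}

A product of random matrices is built from two pieces of data. The first is the \emph{noise}, an ergodic probability measure $\PP$ for the shift $\sigma$ on $\Omega=T^{\ZZ}$, where $T$ is a standard Borel space. We write $p$ for its one-dimensional marginal. The second is a \emph{cocycle}, a measurable map $t\mapsto A_t\in\GL_d(\CC)$ such that $\log^+\|A_t^{\pm1}\|$ is $p$-integrable. The \emph{Lyapunov exponents} $\lambda_1(A)\geq\dots\geq\lambda_d(A)$ are the almost sure growth rates of the singular values of
\[
A^n_\omega=A_{\omega_{n-1}}\cdots A_{\omega_0}.
\]
This paper addresses the following problem: \emph{for which noises do the exponents depend continuously on the matrices?}

For i.i.d.\ noise, Furstenberg and Kifer~\cite{FK} and Hennion~\cite{Hen} proved continuity at \emph{quasi-irreducible} cocycles, those whose nonzero invariant subspaces all carry the top exponent. For compactly supported laws, this hypothesis was removed by Bocker and Viana~\cite{BV} when $d=2$ and by Avila, Eskin and Viana~\cite{AEV} in general. Moduli of continuity were obtained recently in~\cite{BSTV,Bar,LV}.

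Less is known for dependent noise. In dimension two, continuity holds for finite Markov chains, by Malheiro and Viana~\cite{MV}, and for measures with continuous local product structure, by Backes, Brown and Butler~\cite{BBB}. In higher dimensions, Duarte and Klein~\cite{DK} treat uniformly mixing Markov chains under an irreducibility assumption. All these results impose a uniform control on the dependence between past and future. Some hypothesis is necessary, since Johnson~\cite{Joh} found discontinuities for almost periodic Schr\"odinger equations. We show that qualitative hypotheses suffice, in every dimension and at every cocycle.

\subsection{Holomorphic families}
When $T$ is infinite we have to specify how the matrices vary.

\begin{defi}\label{def:family}
A \emph{holomorphic family} on a complex manifold $Z$ is a map $(t,z)\mapsto A_t(z)\in\GL_d(\CC)$, measurable in $t$ and holomorphic in $z$, such that
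\begin{equation}\label{eq:moment}
\int\sup_{z\in K}\log^+\|A_t(z)^{\pm1}\|\,dp(t)<\infty\quad\text{for every compact set }K\subset Z.
\end{equation}
\end{defi}

We write $\omega=(x,y)$, where $x=(\omega_i)_{i<0}$ is the \emph{past} and $y=(\omega_i)_{i\geq0}$ is the \emph{future}. Their laws are denoted by $\PP^-$ and $\PP^+$.

\begin{defi}\label{def:noise}
We consider three conditions on a noise $\PP$.
\begin{enumerate}[leftmargin=1.4cm,itemsep=0.1cm]
\item[\NS] \emph{Nonsingularity:} $\PP$ and $\PP^-\times\PP^+$ are not mutually singular.
\item[\HR] \emph{Harris condition:} $\PP$ is a Markov measure with kernel $Q$, and there are $m\geq1$, $\varepsilon>0$, a probability $\nu$ on $T$ and a set $T_0$ with $p(T_0)>0$ such that $Q^m(t,\cdot)\geq\varepsilon\nu$ for all $t\in T_0$.
\item[\FE] \emph{Finite energy:} the conditional law of $\omega_0$ given $(\omega_i)_{i\neq0}$ is almost surely equivalent to $p$.
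\end{enumerate}
\end{defi}

Condition \NS{} holds for i.i.d.\ noise, for measures with local product structure, and whenever past and future have finite mutual information. Condition \HR{} holds for every positive Harris recurrent chain~\cite[Chapter~5]{MT}. Condition \FE{} does not imply any form of mixing.

\begin{mainthm}\label{thm:A}
Assume that the noise satisfies \NS, \HR{} or \FE. Then, for every holomorphic family $A$ in any dimension $d$, the functions $z\mapsto\lambda_j(A(z))$, $j=1,\dots,d$, are continuous on $Z$.
\end{mainthm}

\begin{rem}[Scope]
The noise is fixed in Theorem~\ref{thm:A}, and the parameter space has finite dimension. The theorems of~\cite{AEV,BBB} allow infinite-dimensional perturbations of bounded cocycles, so they are not special cases of it.
\end{rem}

\subsection{Finitely many matrices}
Let $T$ be finite. The noise is \emph{weak Bernoulli} if the law of $(x,\sigma^my)$ converges to $\PP^-\times\PP^+$ in total variation as $m\to\infty$. It is \emph{very weak Bernoulli} if $(\Omega,\PP,\sigma)$ is isomorphic to a Bernoulli shift. The first property implies the second~\cite{FO}.

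\begin{maincor}\label{cor:B}
Let $T$ be finite, and assume that the noise is weak Bernoulli or satisfies \FE. Then $\lambda_1,\dots,\lambda_d$ are continuous on $\GL_d(\CC)^T$ for every $d$.
\end{maincor}

To our knowledge, both cases are new even for $d=2$. The weak Bernoulli hypothesis cannot be relaxed to the very weak Bernoulli property.

\begin{mainthm}\label{thm:C}
There is a very weak Bernoulli noise on three symbols for which $\lambda_1$ is not continuous on $\mathrm{SL}_2(\RR)^3$. This noise is a function of a stationary ergodic Markov chain.
\end{mainthm}

In particular, the minorization in \HR{} cannot be omitted. On the other hand, take any noise on a finite set, and independently replace each symbol, with probability $\varepsilon>0$, by a uniformly chosen one. The new noise is ergodic and satisfies \FE. So errors at an arbitrarily small rate always restore continuity.

\subsection{Representations and flat bundles}
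Let $\Lambda$ be a lattice in $\mathrm{PSL}_2(\RR)$ and fix a point $o$ of the hyperbolic plane. Denote by $\mathcal N_d$ the set of representations $\varrho:\Lambda\to\GL_d(\CC)$ with \emph{non-expanding cusp monodromy}, meaning that $\varrho(\gamma)$ has only eigenvalues of modulus one when $\gamma$ is parabolic. Given a geodesic ray $c$ from $o$, let $\gamma_so$ be a point of $\Lambda o$ nearest to $c(s)$. For almost every ray, the singular values of $\varrho(\gamma_s)^{-1}$ have growth rates $\lambda_1(\varrho)\geq\dots\geq\lambda_d(\varrho)$ which do not depend on the ray. These are the Lyapunov exponents of the associated flat bundle over the geodesic flow. They were studied by Deroin and Dujardin~\cite{DD} in rank two and by Eskin, Kontsevich, M\"oller and Zorich~\cite{EKMZ} in general.

\begin{mainthm}\label{thm:D}
For every lattice $\Lambda<\mathrm{PSL}_2(\RR)$ and every $d$, the exponents $\lambda_1,\dots,\lambda_d$ are continuous on $\mathcal N_d$.
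\end{mainthm}

For example, the hypergeometric group with parameters $(\alpha,\beta)\in\RR^{2d}$ is generated by the companion matrices of $\prod_j(X-e^{2\pi i\alpha_j})$ and $\prod_j(X-e^{2\pi i\beta_j})$. It defines an element of $\mathcal N_d$ for the thrice punctured sphere. Its exponents are therefore continuous on all of $\RR^{2d}$, including the walls $\alpha_i=\beta_j$ where the group is reducible.

\subsection{Method of proof}
The proofs in~\cite{AEV,BBB,BV} estimate the mass that stationary measures of the perturbed cocycles give to a neighborhood of a slow invariant subspace. We avoid such estimates. Given $z_k\to z_0$, we conjugate $A(z_k)$ by matrices which may diverge, so that the conjugates tend to a \emph{different} limit. The new limit has the same top exponent as $A(z_0)$ and is quasi-irreducible. This is an analytic version of Ribet's lemma on lattices in $p$-adic representations~\cite{Rib}; see Bella\"iche~\cite{Bel} for higher dimensions. It then remains to extend the criterion of Furstenberg and Kifer to the noises of Definition~\ref{def:noise}.

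\subsection{Organization of the paper}
Section~\ref{sec:equator} gives a continuity criterion valid for any noise, and Section~\ref{sec:renorm} constructs the new limit. Theorem~\ref{thm:A} and Corollary~\ref{cor:B} are proved in Section~\ref{sec:A}. Theorems~\ref{thm:C} and~\ref{thm:D} are proved in Sections~\ref{sec:C} and~\ref{sec:D}.

\section{The equator of a cocycle over an arbitrary noise}\label{sec:equator}

For $\omega=(x,y)$, let $x_n=xy_0\cdots y_{n-1}$ be the past of $\sigma^n\omega$. The sequence $(x_n)$ is a stationary Markov chain. We fix a version of its kernel and write $\PP_x$ and $\EE_x$ for the resulting law of $y$ given $x$ and its expectation. We also write $A^n_y$ for $A^n_\omega$.

The \emph{slow space} of a cocycle $A$ is
\[
V_A(y)=\Big\{v\in\CC^d:\ \limsup_{n\to\infty}\tfrac1n\log\|A^n_yv\|<\lambda_1(A)\Big\}.
\]
It is a subspace, depends measurably on $y$, and satisfies $A_{y_0}V_A(y)=V_A(\sigma y)$. By Oseledets' theorem, in the form given in~\cite{Rue}, the following holds for almost every $y$. The upper limit above is a limit for all $v$, and $((A^n_y)^*A^n_y)^{1/2n}$ converges to a matrix whose largest eigenvalue is $e^{\lambda_1(A)}$, with eigenspace $V_A(y)^\perp$. The corresponding spectral projections also converge. Hence, along any subsequence,
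\begin{equation}\label{eq:oseledets}
v_n\to v\notin V_A(y)\quad\Longrightarrow\quad\tfrac1n\log\|A^n_yv_n\|\to\lambda_1(A).
\end{equation}

\begin{defi}
The \emph{equator} of $A$ at the past $x$ is the subspace
\[
E_A(x)=\{v\in\CC^d:\ v\in V_A(y)\text{ for $\PP_x$-a.e.\ }y\}.
\]
\end{defi}

For i.i.d.\ noise the next two results are due to Furstenberg and Kifer~\cite{FK}. Versions for random bundle maps appear in~\cite[Chapter~III]{Kif} and~\cite{BNM}. We give direct proofs of the statements we need.

\begin{lem}\label{lem:equator}
The map $E_A$ is measurable, and
\begin{enumerate}[label=(\roman*)]
\item $A_{y_0}E_A(x)=E_A(x_1)$ for $\PP$-a.e.\ $(x,y)$;
\item for $\PP^-$-a.e.\ $x$ and every $v\notin E_A(x)$, we have $\PP_x(v\in V_A(y))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P_y$ be the orthogonal projection onto $V_A(y)^\perp$ and set $M(x)=\EE_xP_y$. Then $E_A(x)=\ker M(x)$, which gives measurability. Put $q(x,v)=\PP_x(v\in V_A(y))$. By the Markov property,
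\begin{equation}\label{eq:martingale}
q(x_n,A^n_yv)=\PP_x\big(v\in V_A(y)\mid y_0,\dots,y_{n-1}\big).
\end{equation}
Taking $n=1$ and $v$ in a basis of $E_A(x)$, we get $A_{y_0}E_A(x)\subset E_A(x_1)$ almost surely. The dimensions of the two sides have the same law, so (i) follows.

For almost every $x$ we have $M(x)\neq0$. Let $\delta(x)$ be its least positive eigenvalue. Take $v\notin E_A(x)$ and let $u\neq0$ be its component orthogonal to $E_A(x)$. Since $P_yu=P_yv$ for $\PP_x$-a.e.\ $y$,
\[
\delta(x)\|u\|^2\leq\langle M(x)u,u\rangle\leq(1-q(x,v))\|u\|^2 .
\]
Thus $q(x,v)\leq1-\delta(x)$ for all $v\notin E_A(x)$.

By (i) and Poincar\'e recurrence, almost every $x$ has the following property: $\PP_x$-almost surely, $A^n_yE_A(x)=E_A(x_n)$ for all $n$ and $\limsup\delta(x_n)>0$. Fix such an $x$ and any $v\notin E_A(x)$. The martingale~\eqref{eq:martingale} is at most $1-\delta(x_n)$, and it converges almost surely to the indicator of the event $v\in V_A(y)$. So this event is null.
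\end{proof}

\begin{prop}\label{prop:criterion}
Let $B^{(k)}$ and $B$ be cocycles with $B^{(k)}_t\to B_t$ for $p$-a.e.\ $t$. Assume that $\log^+\|(B^{(k)}_t)^{\pm1}\|\leq\psi(t)$ for all $k$, where $\psi\in L^1(p)$. If $E_B=\{0\}$ almost surely, then
\[
\liminf_{k\to\infty}\lambda_1(B^{(k)})\geq\lambda_1(B).
\]
\end{prop}

\begin{proof}
For a cocycle $A$, define
\[
\phi_n^A(x)=\frac1n\min_{\|v\|=1}\EE_x\log\|A^n_yv\|.
\]
Conditioning successively on $x,x_n,x_{2n},\dots$ gives $\EE\log\|A^{jn}_yv\|\geq jn\int\phi^A_n\,d\PP^-$ for every unit vector $v$ and every $j$. Hence $\lambda_1(A)\geq\int\phi^A_n\,d\PP^-$. For fixed $n$, dominated convergence gives $\int\phi_n^{B^{(k)}}d\PP^-\to\int\phi_n^B\,d\PP^-$. It therefore suffices to show that $\int\phi^B_n\,d\PP^-\to\lambda_1(B)$ along a subsequence.

The averages $\psi_n(y)=\frac1n\sum_{i<n}\psi(y_i)$ converge in $L^1(\PP)$, and $|\frac1n\log\|B^n_yv\||\leq\psi_n(y)$ for unit vectors $v$. Restrict $n$ to a subsequence along which $\psi_n$ converges in $L^1(\PP_x)$ for almost every $x$. Fix a typical $x$ and let $v_n$ realize the minimum in $\phi^B_n(x)$. If $v_n\to v$ along a further subsequence, then $v\notin V_B(y)$ for $\PP_x$-a.e.\ $y$, by Lemma~\ref{lem:equator}(ii). By~\eqref{eq:oseledets} and uniform integrability, $\phi^B_n(x)\to\lambda_1(B)$ along that further subsequence. By compactness of the sphere, $\phi^B_n(x)\to\lambda_1(B)$. Finally $|\phi^B_n(x)|\leq\EE_x\psi_n$, and these bounds converge in $L^1(\PP^-)$. So the integrals converge too.
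\end{proof}

\section{Renormalization of holomorphic families}\label{sec:renorm}

Write $\|\cdot\|_K$ for the supremum norm on $K$, and $\mathcal O_{z_0}$ for the ring of holomorphic germs at $z_0$. This ring is Noetherian. We use Cartan's theorem on division with bounds~\cite[Chapter~II, Section~D]{GR}.

\begin{thm}\label{thm:cartan}
Let $F_1,\dots,F_r:U\to\CC^N$ be holomorphic on a neighborhood $U$ of $z_0$. There are a compact neighborhood $K\subset U$ of $z_0$ and a constant $C$ with the following property. If $F:U\to\CC^N$ is holomorphic and its germ lies in $\sum_j\mathcal O_{z_0}F_j$, then $F=\sum_jh_jF_j$ on $K$, where the $h_j$ are holomorphic and $\|h_j\|_K\leq C\|F\|_K$.
\end{thm}

We also use the density theorem: if $S_1,\dots,S_l$ are pairwise non-isomorphic simple modules of finite dimension over a complex algebra, then the algebra maps onto $\prod_i\mathrm{End}(S_i)$.

\begin{prop}\label{prop:ribet}
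Let $\mathcal R$ be a unital complex algebra of holomorphic maps $Z\to M_d(\CC)$. Denote by $W_z$ the space $\CC^d$ on which $a\in\mathcal R$ acts by $a(z)$. Let $z_k\to z_0$ and let $S$ be a composition factor of $W_{z_0}$. After passing to a subsequence, there are $e\geq1$, a compact set $K$, a constant $C$ and unital homomorphisms $\rho_k,\rho:\mathcal R\to M_e(\CC)$ such that
\begin{enumerate}[label=(\alph*)]
\item $\rho_k$ is isomorphic to a quotient of $W_{z_k}$;
\item $\|\rho_k(a)\|\leq C\|a\|_K$ and $\rho_k(a)\to\rho(a)$ for every $a\in\mathcal R$;
\item every composition factor of $\rho$ is a composition factor of $W_{z_0}$;
\item every simple submodule of $\rho$ is isomorphic to $S$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $b\in\mathcal R$ acting as the identity on $S$ and as zero on the composition factors of $W_{z_0}$ that are not isomorphic to $S$. The spectrum of $b(z_0)$ contains $1$ and lies in $\{0,1\}$. For $z$ near $z_0$, let $\Pi(z)\neq0$ be the spectral projection of $b(z)$ for the disc $D=\{|\zeta-1|<1/2\}$. It is holomorphic in $z$.

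The germs $\Pi a$, $a\in\mathcal R$, generate an $\mathcal O_{z_0}$-module. Finitely many of them, say $\Pi a_1,\dots,\Pi a_r$ with $a_1=I$, already generate it. Let $K$ be given by Theorem~\ref{thm:cartan} for these maps. We may assume that $z_k\in K$ for all $k$. Define
\[
J_k:\CC^d\to(\CC^d)^r,\qquad J_kv=\big(\Pi(z_k)a_j(z_k)v\big)_{j=1}^r .
\]
For $a\in\mathcal R$ we can write $\Pi a_ia=\sum_jh_{ij}\Pi a_j$ on $K$, with $\|h_{ij}\|_K$ bounded by a fixed multiple of $\|a\|_K$. Hence there is $C$, independent of $a$, $k$ and $v$, such that
\[
\|J_ka(z_k)v\|\leq C\|a\|_K\|J_kv\|.
\]
Consequently $\rho_k(a)J_kv=J_ka(z_k)v$ defines a representation of $\mathcal R$ on the image of $J_k$, with $\|\rho_k(a)\|\leq C\|a\|_K$. Along a subsequence these images have the same dimension $e\geq1$, and we identify them isometrically with $\CC^e$. The algebra $\mathcal R$ is separable for $\|\cdot\|_K$, so a further subsequence of $(\rho_k)$ converges pointwise to a unital homomorphism $\rho$. This proves (a) and (b).

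By (a), the spectrum of $\rho_k(a)$ lies in that of $a(z_k)$. So the spectrum of $\rho(a)$ lies in that of $a(z_0)$. If (c) failed, some $a$ would act as the identity on a composition factor of $\rho$ and as zero on all those of $W_{z_0}$. Then $a(z_0)$ would be nilpotent and $\rho(a)$ would not, which is impossible.

Let $P_k$ and $P$ be the spectral projections of $\rho_k(b)$ and $\rho(b)$ for $D$. Then $P_kJ_k=J_k\Pi(z_k)$, and $P_k\to P$ because the spectrum of $\rho(b)$ lies in $\{0,1\}$. Since $a_1=I$, the first component of $J_k\Pi(z_k)u$ is $\Pi(z_k)u$. Thus $\|\Pi(z_k)u\|\leq\|P_kJ_ku\|$ for every $u$. Taking $u=a_j(z_k)v$, we obtain
\[
\|J_kv\|^2\leq\sum_{j=1}^r\|P_k\rho_k(a_j)J_kv\|^2 .
\]
In the limit, $\|w\|^2\leq\sum_j\|P\rho(a_j)w\|^2$ for all $w\in\CC^e$. So $P$ does not vanish on any nonzero submodule, that is, $\rho(b)$ has the eigenvalue $1$ on each of them. By (c) and the choice of $b$, this gives (d).
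\end{proof}

We now apply this to a holomorphic family $A$. Continuity is a local question, so we take $Z$ to be a polydisc. Let $\mathcal H$ be the group of holomorphic maps $Z\to\GL_d(\CC)$ with the topology of locally uniform convergence. Let $\mathcal G\subset\mathcal H$ be the support of the law of $A_t$, and let $\mathcal R$ be the algebra generated by the elements of $\mathcal G$ and their inverses.

Each composition factor of $W_{z_0}$ defines a cocycle. The top exponent of a block triangular cocycle is the largest top exponent of its diagonal blocks~\cite{FK,Hen}. We can therefore choose a factor $S$ with $\lambda_1(S)=\lambda_1(A(z_0))$. Given $z_k\to z_0$, apply Proposition~\ref{prop:ribet} with this $S$ and set $B_t=\rho(A_t)$. We call $B$ a \emph{renormalized limit} of $A$ at $z_0$. It is a cocycle by (b) and~\eqref{eq:moment}. By (c) and (d),
\begin{equation}\label{eq:same}
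\lambda_1(B)=\lambda_1(S)=\lambda_1(A(z_0)).
\end{equation}

\begin{cor}\label{cor:reduction}
Assume that $E_B$ is almost surely constant for every renormalized limit $B$ of $A$ at $z_0$. Then $z\mapsto\lambda_1(A(z))$ is continuous at $z_0$.
\end{cor}

\begin{proof}
The function is the infimum of the continuous functions $\frac1n\EE\log\|A^n_y(z)\|$, so it is upper semicontinuous. Let $z_k\to z_0$ and pass to a subsequence with a renormalized limit $B$. By Lemma~\ref{lem:equator}(i), the constant subspace $E_B$ is invariant under almost every $B_t$. Since $\rho$ is continuous by (b), it is invariant under $\rho(\mathcal G)$ and hence is a submodule. If it were nonzero, it would contain a copy of $S$ by (d). This contradicts~\eqref{eq:same}, because $E_B\subset V_B(y)$ almost surely.

So $E_B=\{0\}$. By (b) and~\eqref{eq:moment}, Proposition~\ref{prop:criterion} applies to $B^{(k)}_t=\rho_k(A_t)$. Together with (a), it gives
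\[
\liminf_k\lambda_1(A(z_k))\geq\liminf_k\lambda_1(B^{(k)})\geq\lambda_1(B)=\lambda_1(A(z_0))
\]
along the subsequence. As the original sequence was arbitrary, lower semicontinuity follows.
\end{proof}

\section{Constancy of the equator: Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}}\label{sec:A}

Exterior powers of a holomorphic family are holomorphic families, and $\lambda_1(\wedge^jA)=\lambda_1(A)+\dots+\lambda_j(A)$. So it is enough to treat $\lambda_1$. In each of the three cases we first replace the noise and the family by new ones, in a way that multiplies $\lambda_1$ by a positive constant. We then check the hypothesis of Corollary~\ref{cor:reduction}.

\subsection{Proof of Theorem~\ref{thm:A} under \NS}
Let $f\neq0$ be the density of the absolutely continuous part of $\PP$ with respect to $\PP^-\times\PP^+$, and put $f_x=f(x,\cdot)$. Then $\PP_x\geq f_x\PP^+$ for almost every $x$. Since $L^1(\PP^+)$ is separable, there is a nonzero function $f_*\geq0$ such that
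\[
X_0=\{x:\ \|f_x-f_*\|_1<\|f_*\|_1/2\}
\]
has measure $\theta=\PP^-(X_0)>0$. For $x,x'\in X_0$ we have $\int\min(f_x,f_{x'})\,d\PP^+>0$. After discarding a null set, it follows that
\begin{equation}\label{eq:overlap}
\PP_x\wedge\PP_{x'}\neq0\quad\text{for all }x,x'\in X_0 .
\end{equation}

Condition on $x\in X_0$ and cut $\omega$ into words at the times $n\in\ZZ$ when the past of $\sigma^n\omega$ lies in $X_0$. Denote the nonnegative cutting times by $0=\tau_0<\tau_1<\cdots$. The words form an ergodic stationary process with values in $\bigsqcup_{n\geq1}T^n$, and its past carries the same information as $x$. To each word we attach the product of the corresponding maps $A_t$. By Kac's formula this is a holomorphic family and $\tau_j/j\to1/\theta$ almost surely. Its top exponent is therefore $\lambda_1(A(z))/\theta$.

Let $B$ be a renormalized limit of this induced family, with homomorphism $\rho$. The cutting of $y$ depends on $x$, so we write $V_B(x,y)$ for the slow space. The product of the first $j$ matrices of $B$ is $\rho(A^{\tau_j}_y)$, where $A^n_y$ is regarded as an element of $\mathcal H$. Almost surely, for every $v$,
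\begin{equation}\label{eq:induced}
v\in V_B(x,y)\quad\Longleftrightarrow\quad\lim_{j\to\infty}\frac1{\tau_j}\log\|\rho(A^{\tau_j}_y)v\|<\theta\lambda_1(B),
\end{equation}
and the limit exists.

Choose a set $X_1$ of pasts, depending on finitely many coordinates, with $\PP^-(X_0\triangle X_1)<\theta$. Call $(x,y)$ \emph{typical} if~\eqref{eq:induced} holds and $(x_n)$ visits $X_0$, $X_0\setminus X_1$ and $X_1\setminus X_0$ with the frequencies given by $\PP^-$. Suppose that $(x,y)$ and $(x',y)$ are both typical. For large $n$ we have $x_n\in X_1$ if and only if $x'_n\in X_1$. Hence the times at which both $x_n$ and $x'_n$ lie in $X_0$ have lower density at least $\theta-\PP^-(X_0\triangle X_1)>0$. So the two cuttings of $y$ have infinitely many times in common. Computing the limit in~\eqref{eq:induced} along these times, we find that $V_B(x,y)=V_B(x',y)$.

Now let $x,x'$ belong to the subset of full measure of $X_0$ on which Lemma~\ref{lem:equator}(ii) holds for $B$ and almost every future is typical. If $v\in E_B(x)$, then $v\in V_B(x',y)$ for $(\PP_x\wedge\PP_{x'})$-a.e.\ $y$. By~\eqref{eq:overlap} this event has positive $\PP_{x'}$-measure, so $v\in E_B(x')$ by Lemma~\ref{lem:equator}(ii). Thus $E_B$ is almost surely constant, and Corollary~\ref{cor:reduction} applies.\qed

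\subsection{Proof of Theorem~\ref{thm:A} under \HR}
We first express the chain in terms of i.i.d.\ variables. Such representations are used in~\cite{BMNNT} to carry results from i.i.d.\ to Markov noise. The one we need comes from Nummelin's splitting~\cite{Num}; see also~\cite[Section~17.3]{MT}.

Generate the skeleton $(\omega_{mi})$ as follows. When $\omega_{mi}\in T_0$, toss a coin with success probability $\varepsilon$. After a success draw $\omega_{m(i+1)}$ from $\nu$, and after a failure draw it from the normalization of $Q^m(\omega_{mi},\cdot)-\varepsilon\nu$. Outside $T_0$ use $Q^m$. Then fill in the intermediate states independently, according to their conditional law given the two adjacent skeleton states.

Start from $\nu$, and begin a new block at each state drawn after a success. In the stationary version of this construction, successes have probability $\varepsilon p(T_0)$. By Poincar\'e recurrence and Kac's inequality, the length $\ell$ of the first block is finite and
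\begin{equation}\label{eq:kac}
\varepsilon p(T_0)\,\EE\sum_{i<\ell}\psi(\omega_i)\leq m\int\psi\,dp\quad\text{for every measurable }\psi\geq0.
\end{equation}
Let $\xi_j$ consist of the skeleton states of the $j$th block and an independent uniform variable used to fill it in. The $\xi_j$ are i.i.d., with law $\eta$ say. The $j$th block is a function of $(\xi_j,\xi_{j+1})$, since filling it in also requires the first state of the next block.

Let $\hat A_{\xi_j,\xi_{j+1}}\in\mathcal H$ be the product along this block. By~\eqref{eq:kac}, $\hat A$ is a holomorphic family over the noise $(\xi_j,\xi_{j+1})_{j\in\ZZ}$. From $p\geq\varepsilon p(T_0)\nu$ we get $\nu\ll p$, and hence $\lambda_1(\hat A(z))=\EE[\ell]\,\lambda_1(A(z))$.

The equator of $\hat A(z)$ may genuinely depend on $\xi_0$, so we make one more change. The map $\xi\mapsto\hat A_{\xi,\cdot}$ takes values in the separable metrizable space of measurable $\mathcal H$-valued functions with convergence in $\eta$-probability. Choose $\xi_*$ such that $H_{\xi'}=\hat A_{\xi_*,\xi'}$ lies in the support of the law of this map and satisfies~\eqref{eq:moment} with respect to $\eta$. Almost every point has both properties. Put
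\[
\tilde A_{\xi,\xi'}=H_{\xi'}^{-1}\hat A_{\xi,\xi'}H_\xi .
\]
This is a holomorphic family with the same exponents as $\hat A$.

Let $B$ be a renormalized limit of $\tilde A$, with homomorphism $\rho$. The conditional law of the future depends on the past only through $\xi_0$, so $E_B=E(\xi_0)$. Lemma~\ref{lem:equator}(i) gives $\rho(\tilde A_{\xi,\xi'})E(\xi)=E(\xi')$ almost everywhere. Therefore, for almost every $\xi$,
\begin{equation}\label{eq:triple}
\rho\big(\tilde A_{\xi,\xi'}\tilde A_{\xi,\xi''}^{-1}\big)E(\xi'')=E(\xi')\quad\text{for a.e.\ }(\xi',\xi'').
\end{equation}
By the choice of $\xi_*$, there is a sequence of such points $\xi$ along which $\hat A_{\xi,\xi'}\to H_{\xi'}$ for almost every $\xi'$. Along this sequence,
\[
\tilde A_{\xi,\xi'}\tilde A_{\xi,\xi''}^{-1}=H_{\xi'}^{-1}\hat A_{\xi,\xi'}\hat A_{\xi,\xi''}^{-1}H_{\xi''}\longrightarrow I\quad\text{in }\mathcal H
\]
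for almost every $(\xi',\xi'')$. Since $\rho$ is continuous, \eqref{eq:triple} yields $E(\xi'')=E(\xi')$ almost everywhere. Corollary~\ref{cor:reduction} completes the proof.\qed

\subsection{Proof of Theorem~\ref{thm:A} under \FE}
We use the following standard fact from Clifford theory. Recall that the socle of a module is the sum of its simple submodules.

\begin{lem}\label{lem:clifford}
Let $\mathcal L$ be a unital algebra of complex matrices, normalized by an invertible matrix $g$. Then $g$ permutes the isotypic components of the $\mathcal L$-socle. If $g$ preserves the component $W\otimes\CC^l$, where $W$ is simple, then it acts there as $g_0\otimes h$ with $g_0\in\GL(W)$ and $h\in\GL_l(\CC)$.
\end{lem}

\begin{proof}
The matrix $g$ sends isomorphic simple submodules to isomorphic simple submodules. By Burnside's theorem, $\mathcal L$ acts on $W\otimes\CC^l$ as $\mathrm{End}(W)\otimes I$. Conjugation by $g$ is an automorphism of this algebra, so it is conjugation by some $g_0\otimes I$. The commutant of the algebra is $I\otimes M_l(\CC)$.
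\end{proof}

Applying \FE{} at one site after another, we see that
\begin{equation}\label{eq:FE}
\text{the law of $(y_0,\dots,y_{n-1})$ given $(x,\sigma^ny)$ is almost surely equivalent to $p^n$.}
\end{equation}
Fix $z_0$. Let $\mathcal G^n$ be the set of products of $n$ elements of $\mathcal G$. Choose $n_0$ so that $W_{z_0}$ has the largest possible number of composition factors under $\mathcal G^{n_0}$. Group the symbols into blocks of length $n_0$ and condition on one of the finitely many ergodic components of $\sigma^{n_0}$. This multiplies the exponents by $n_0$. It preserves \FE, by~\eqref{eq:FE} and because invariant sets are measurable with respect to the past. We may thus assume that $n_0=1$. Then every composition factor of $W_{z_0}$ remains irreducible under $\mathcal G^n$ for all $n$. By Proposition~\ref{prop:ribet}(c), the same is true for a renormalized limit $B_t=\rho(A_t)$.

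Let $\mathcal M_n$ be the linear span of $\rho(\mathcal G^n)$, and fix $g\in\rho(\mathcal G)$. The spaces $g^{-n}\mathcal M_n$ contain $I$ and increase with $n$, so they equal a fixed space $\mathcal L$ for large $n$. The inclusion $\mathcal M_ng\subset\mathcal M_{n+1}$ shows that $g$ normalizes $\mathcal L$. The inclusion $\mathcal M_n\mathcal M_n\subset\mathcal M_{2n}$ then shows that $\mathcal L$ is an algebra. Almost surely $g^{-n}B^n_y$ is an invertible element of $\mathcal L$ for every $n$. In particular, $\mathcal M_n=B^n_y\mathcal L$ for large $n$.

\emph{Every composition factor $S'$ of $\rho$ is a simple $\mathcal L$-module.} Indeed, some power $g^n$ preserves an isotypic component $W\otimes\CC^l$ of the $\mathcal L$-socle of $S'$, and acts on it as $g_0\otimes h$. If $u$ is an eigenvector of $h$, then $W\otimes u$ is invariant under $g^n\mathcal L\supset\mathcal M_n$. So $W\otimes u=S'$.

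Suppose now that $E_B\neq\{0\}$ with positive probability. Almost surely $B^n_yE_B(x)\subset V_B(\sigma^ny)$. By~\eqref{eq:FE}, this inclusion remains true when $(y_0,\dots,y_{n-1})$ is replaced by $p^n$-almost any word. The products along a set of words of full measure span $\mathcal M_n$, since $\rho$ is continuous. Hence $\mathcal M_nE_B(x)\subset V_B(\sigma^ny)$, and taking $n$ large gives
\[
\mathcal LE_B(x)\subset V_B(y)\quad\text{almost surely.}
\]
We can therefore fix $y$ such that $V_B(y)$ contains a simple $\mathcal L$-module $W'$. By~\eqref{eq:same}, we may also require that the norms of the products along $y$, acting on $S$, grow at the rate $\lambda_1(B)$.

Take a composition series $0=F_0\subset F_1\subset\cdots$ of $\rho$ and the least $i$ with $W'\subset F_i$. Both $W'$ and $gW'$ project isomorphically onto the simple $\mathcal L$-module $F_i/F_{i-1}$. So $g$ preserves the isotypic component $W\otimes\CC^l$ containing $W'$. By Lemma~\ref{lem:clifford}, $B^n_y$ acts there as $G_n\otimes h^n$ for some $G_n\in\GL(W)$. Write $W'=W\otimes u'$, and let $u$ be an eigenvector of $h$ for an eigenvalue of least modulus. The exponential growth rate of $h^nu$ is at most that of $h^nu'$. Hence $W\otimes u\subset V_B(y)$.

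But $W\otimes u$ is invariant under $g\mathcal L\supset\rho(\mathcal G)$, so it is a simple submodule of $\rho$. It is isomorphic to $S$ by Proposition~\ref{prop:ribet}(d), and this contradicts the choice of $y$. Thus $E_B=\{0\}$ almost surely, and Corollary~\ref{cor:reduction} applies.\qed

\subsection{Proof of Corollary~\ref{cor:B}}
The coordinate maps on $Z=\GL_d(\CC)^T$ form a holomorphic family. It remains to check that a weak Bernoulli noise satisfies \NS. This is known, see Ledrappier~\cite{Led}, and the argument is short.

Suppose that $\PP(N)=1$ and $(\PP^-\times\PP^+)(N)=0$. For a word $w\in T^m$, the measure $Y\mapsto\PP^+(wY)$ is at most $\PP^+$, so it has a density $f_w$. The set
\[
N_m=\bigcup_{w\in T^m}\{(x,y):\ f_w(y)>0\ \text{and}\ (x,wy)\in N\}
\]
is null for $\PP^-\times\PP^+$, while $(x,\sigma^my)\in N_m$ almost surely. So the law of $(x,\sigma^my)$ is singular to $\PP^-\times\PP^+$ for every $m$, and $\PP$ is not weak Bernoulli.\qed

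\section{A very weak Bernoulli counterexample: Proof of Theorem~\ref{thm:C}}\label{sec:C}

We build a discontinuity over an odometer by periodic approximation, a classical device for almost periodic cocycles (compare~\cite{Joh}). We then make the base Bernoulli by a random time change, as Adler and Shields~\cite{AS} did for circle rotations.

Let $T=\{\mathsf i,\mathsf d,\mathsf r\}$. For $z\in\RR$, let $A_{\mathsf i}=I$, let $A_{\mathsf d}=\mathrm{diag}(e^2,e^{-2})$, and let $A_{\mathsf r}(z)=R_z$ be the rotation by the angle $z$. Write $A_w(z)$ for the product along a word $w$.

\begin{lem}\label{lem:words}
There are words $w_k$ of lengths $n_k$, nested compact intervals $I_k$ with $0<|I_k|\leq2^{-k}$, and points $z_{k+1}\in I_k$ such that, for all $k\geq0$,
\begin{enumerate}[label=(\roman*)]
\item the spectral radius of $A_{w_k}(z)$ exceeds $e^{n_k}$ for every $z\in I_k$;
\item $A_{w_{k+1}}(z_{k+1})^2=-I$;
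\item $w_{k+1}=w_k^{m_k}\mathsf r^{j_k}$, where $n_k$ divides $j_k$ and $j_k/n_{k+1}\leq2^{-k}/n_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $w_0=\mathsf d$ and $I_0=[0,1]$. Given $w_k$ and $I_k$, choose a multiple $j$ of $n_k$ so large that $R_{jz'}=I$ and $R_{jz''}=-I$ for some interior points $z',z''$ of $I_k$. Let $m$ be even. Since $A_{w_k}(z)$ is hyperbolic on $I_k$, the trace of $R_{jz}A_{w_k}(z)^m$ is positive at $z'$ and negative at $z''$. It vanishes at some point $z_{k+1}$ between them, which gives (ii). If $m$ is large, then (iii) holds and the spectral radius at $z'$ exceeds $e^{mn_k+j}$. Take for $I_{k+1}$ a small interval around $z'$.
\end{proof}

Let $z_\infty$ be the common point of the intervals $I_k$, so that $z_k\to z_\infty$. Consider the odometer $\mathbb O=\varprojlim\ZZ/n_k\ZZ$ with its Haar measure. Let $\chi_k(s)$ be the letter of $w_k$ in position $s\bmod n_k$. By (iii), $\chi_k$ converges almost everywhere to a function $\chi$, and $\{\chi\neq\chi_k\}$ has measure at most $2^{1-k}/n_k$. Denote by $L(z)$ the top exponent of $A_{\chi(s)}(z)$ over the ergodic map $s\mapsto s+1$.

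For fixed $n$, subadditivity and (i) give
\[
\frac1n\int\log\|A_{\chi_k(s+n-1)}(z_\infty)\cdots A_{\chi_k(s)}(z_\infty)\|\,ds\geq1 .
\]
Letting $k\to\infty$ and then $n\to\infty$, we obtain $L(z_\infty)\geq1$.

Next cut a typical orbit into consecutive blocks of length $2n_k$, starting at a point congruent to $0$ modulo $n_k$. The blocks that meet $\{\chi\neq\chi_k\}$ have upper density at most $2^{2-k}$, and the product along each of them has norm at most $e^{4n_k}$. At $z=z_k$ the product along any other block is $-I$, by (ii). Hence $L(z_k)\leq2^{3-k}$, and $L$ is discontinuous at $z_\infty$.

Finally, let $(\epsilon_n)$ be i.i.d.\ and uniform on $\{0,1\}$. Let $s_0$ be independent of it and Haar distributed, and set $s_{n+1}=s_n+\epsilon_n$ for $n\in\ZZ$. Define the noise by
\[
\omega_n=\chi(s_n)\ \text{ if }\epsilon_n=1,\qquad\omega_n=\mathsf i\ \text{ if }\epsilon_n=0.
\]
By the law of large numbers $\lambda_1(A(z))=L(z)/2$, so $\lambda_1$ is discontinuous.

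For each $k$, the process $(s_n\bmod n_k,\epsilon_n)$ is an irreducible aperiodic finite Markov chain. It is therefore isomorphic to a Bernoulli shift~\cite{FO}. These factors increase and generate the stationary Markov chain $(s_n,\epsilon_n)$. By Ornstein's theorems~\cite{Orn}, increasing limits of Bernoulli shifts and factors of Bernoulli shifts are Bernoulli. So the chain is Bernoulli, in particular ergodic, and its factor $(\omega_n)$ is very weak Bernoulli.\qed

\section{Flat bundles: Proof of Theorem~\ref{thm:D}}\label{sec:D}

Theorem~\ref{thm:A} does not apply directly. When there are cusps, complex perturbations of $\varrho\in\mathcal N_d$ can have expanding cusp monodromy, and~\eqref{eq:moment} is lost. The following uniform version of the integrability estimate in~\cite{EKMZ} replaces it. Fix generators $g_1,\dots,g_N$ of $\Lambda$ and write $|\gamma|$ for the hyperbolic distance from $o$ to $\gamma o$.

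\begin{lem}\label{lem:cusp}
For all $d$ and $R$ there is $C$ such that $\log\|\varrho(\gamma)\|\leq C(1+|\gamma|)$ for every $\gamma\in\Lambda$ and every $\varrho\in\mathcal N_d$ with $\max_i\|\varrho(g_i)^{\pm1}\|\leq R$.
\end{lem}

\begin{proof}
Choose an invariant family of horoballs at the cusps, at mutual distance at least one and not containing $o$. Choose also a parabolic generator for each of the finitely many cusps. The group acts cocompactly outside the horoballs. A passage of a geodesic through a horoball, winding $n$ times around the cusp, has length $2\log(1+|n|)+O(1)$. Following the geodesic from $o$ to $\gamma o$, we can thus write $\gamma$ as a product of $O(1+|\gamma|)$ factors. Each factor is some $g_i^{\pm1}$ or a power $\pi^{n}$ of a chosen parabolic, and the numbers $\log(1+|n|)$ add up to $O(1+|\gamma|)$. Putting $\varrho(\pi)$ in triangular form by a unitary change of basis, we get $\|\varrho(\pi)^n\|\leq C'(1+|n|)^{d-1}$, with $C'$ depending only on $d$ and $R$. The lemma follows.
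\end{proof}

We represent the geodesic flow by i.i.d.\ noise, using the discretization of Furstenberg~\cite{Fur} and Lyons and Sullivan~\cite{LS}; see also~\cite{BL,DD}. It provides a probability $\mu$ with support $\Lambda$ and $\sum_\gamma|\gamma|\mu(\gamma)<\infty$ with the following property. If the $\omega_i$ are i.i.d.\ with law $\mu$, then $\omega_0\cdots\omega_{n-1}o$ converges to a boundary point whose law is equivalent to Lebesgue measure. This walk has positive speed $\ell$. By~\cite{KM}, its distance from $c(n\ell)$ is $o(n)$, where $c$ is the ray from $o$ to the limit point.

It follows that $|\gamma_s^{-1}\omega_0\cdots\omega_{n-1}|=o(n)$ when $|s-n\ell|\leq\ell$. By Lemma~\ref{lem:cusp}, the numbers $\ell\lambda_j(\varrho)$ are the exponents of the i.i.d.\ cocycle $\gamma\mapsto\varrho(\gamma)^{-1}$. Exterior powers have non-expanding cusp monodromy, so it is enough to treat $\lambda_1$. Upper semicontinuity follows from subadditivity, Lemma~\ref{lem:cusp} and dominated convergence.

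Let $\varrho_k\to\varrho$ in $\mathcal N_d$. Take $Z=\GL_d(\CC)^N$ and $z_k=(\varrho_k(g_i))_i$, and let $\mathcal R$ be generated by the coordinate maps and their inverses. Apply Proposition~\ref{prop:ribet} with a composition factor $S$ of $\varrho$ such that $\lambda_1(S)=\lambda_1(\varrho)$. By (a), each $\rho_k$ defines a quotient representation of $\varrho_k$, which lies in $\mathcal N_e$. So does the limit $\rho$, and $\lambda_1(\rho)=\lambda_1(\varrho)$ by (c) and (d).

The noise is i.i.d., so the equator of $\gamma\mapsto\rho(\gamma)^{-1}$ is constant. It is invariant under $\Lambda$ by Lemma~\ref{lem:equator}(i). It cannot contain a copy of $S$, so it is zero by (d). The $\rho_k$ are uniformly bounded on the generators and their inverses. Hence Lemma~\ref{lem:cusp} gives the domination required in Proposition~\ref{prop:criterion}, and along the subsequence
\[
\liminf_k\lambda_1(\varrho_k)\geq\liminf_k\lambda_1(\rho_k)\geq\lambda_1(\rho)=\lambda_1(\varrho).
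\]
This proves lower semicontinuity and completes the proof.\qed

\end{document}
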